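\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\htop{h_{top}}
\def\K{{\mathcal K}}

\begin{document}
\title[Discontinuity of entropy]{Geodesic flows with discontinuous topological entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that on every closed manifold of dimension at
least four, the topological entropy of the geodesic flow is a
discontinuous function of the Riemannian metric in the $C^\infty$
topology. The jump occurs along a segment in a conformal class, and the
entropy can drop by an arbitrarily large factor. On surfaces the entropy
is known to be continuous. We also show that the topological entropy of a
mechanical system can jump as a function of the energy, above the maximum
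of the potential.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed manifold and let $\mathcal R(M)$ be the space of smooth
Riemannian metrics on $M$ with the $C^\infty$ topology. For
$g\in\mathcal R(M)$ we write $\htop(g)$ for the topological entropy of the
unit-speed geodesic flow. By work of Y. Yomdin \cite{Y} and S. Newhouse
\cite{N}, the function
\[\htop:\mathcal R(M)\to[0,\infty)\]
is upper semicontinuous. When $M$ is a surface it is continuous, because
the entropy is approximated by that of horseshoes (A. Katok \cite{K}; see
\cite{LS} for flows) and horseshoes survive perturbation. In any dimension
it is smooth on the set of metrics with Anosov geodesic flow \cite{KKPW}.
More recently, entropy has been shown to persist even under $C^0$
perturbations in several situations; we refer to \cite{ADMM,AM} for
geodesic flows and to \cite{D} for contactomorphisms.

For general smooth systems in higher dimensions, M. Misiurewicz \cite{Mi}
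showed that entropy is not continuous. The standard mechanism is to place
a chaotic set over a degenerate equilibrium, so that a small perturbation
removes the equilibrium and the orbits leave for good. A geodesic flow,
however, preserves volume, and the orbits come back. If they come back
soon enough and then linger again where the chaotic set used to be, the
entropy is recovered. As far as we know, it has remained open whether
$\htop$ is continuous on $\mathcal R(M)$ for any closed manifold of
dimension greater than two.

The closest example we know is due to L. Butler and G. Paternain
\cite{BP}. They study magnetic flows on the ${\bf Sol}$-manifolds of
A. Bolsinov and I. Taimanov \cite{BT} by reducing the flow to a system with
one degree of freedom. The positive Lyapunov exponent is then the absolute
value of the average, along the reduced orbit, of a drift in the hyperbolic
direction. Near a singular level this average is governed by the
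equilibrium at which the reduced orbit spends most of its time. In
\cite[\S 3.3]{BP} they observe that on a quotient of ${\bf Sol}\times\R$
a suitable magnetic field, however weak, cancels the drift and with it the
topological entropy. That perturbation changes the cohomology class of the
symplectic form. Passing to a Kaluza-Klein metric does not make it
Riemannian, since the intensity of the field becomes a momentum and the
unperturbed level is always present.

The purpose of this paper is to use the same principle, that entropy is an
averaged drift, to settle the Riemannian problem in dimensions at least
four.

\medskip

\noindent{\bf Theorem A.} {\it Let $(M,\bar g)$ be a closed Riemannian
manifold of dimension $n\geq 4$ and let $U\subset M$ be open and non-empty.
There are constants $c,C>0$ with the following property. For every
sufficiently large $R$ there are a smooth metric $g$ and a smooth function
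$u:M\to[-1/2,1/2]$, with $g=\bar g$ and $u=0$ outside $U$, such that
\[\htop(g)\geq cR,\qquad
\htop\big((1+su)g\big)\leq C\log R\quad\mbox{for all }s\in(0,1].\]
In particular, $\htop$ is not lower semicontinuous on $\mathcal R(M)$.}

\medskip

Nothing is assumed about the topology of $M$, so the theorem covers spheres
and tori. It also shows that along a smooth curve of metrics the
discontinuities may fill a Cantor set of positive measure.

\medskip

\noindent{\bf Corollary B.} {\it Let $M$ be a closed manifold of dimension
at least four, $F\subset\R$ a closed set and $\varepsilon>0$. There is a
smooth family $(g_\lambda)_{\lambda\in\R}$ of conformally equivalent metrics
on $M$ with $\htop(g_\lambda)=1$ for $\lambda\in F$ and
$\htop(g_\lambda)<\varepsilon$ for $\lambda\notin F$.}

\medskip

Let us describe the metric $g$. Part of $M$ is a warped product of a
surface with a sphere $N$ whose geodesic flow has positive entropy. There
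the geodesic flow reduces to the motion of a particle on the surface, and
drifts along the geodesics of $N$ at a speed which depends on the position
of the particle. The reduced system has a degenerate equilibrium at which
the drift has size $R$. This accounts for the entropy of $g$, and the
conformal factor $1+su$ removes the equilibrium.

The main work is to control the orbits which pass near the equilibrium and
return. We arrange that the only orbit leaving the equilibrium is
asymptotic to a degenerate closed geodesic of the surface, where the drift
is small. An orbit which drifts a distance $T$ along $N$ near the
equilibrium is then held near that closed geodesic for a time at least
proportional to $T$, so its average drift is bounded independently of $R$.
For this to work, the orbit has to leave with an error $O(T^{-3})$ in the
direction that matters. We obtain this precision by taking an integrable
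H\'enon-Heiles potential as the local model of the equilibrium.

The local model is analysed in Section \ref{core}, and Theorem A is proved
in Section \ref{proof}. Subsection \ref{var} contains the application to
mechanical systems. Our method does not decide the case $n=3$, see
Subsection \ref{three}.

\section{Preliminaries}
Let $(B,g_B)$ be a surface, $(N,g_N)$ a closed Riemannian manifold and $V$
a positive function on $B$. The geodesic flow of the warped product
$g_B+V^{-1}g_N$ has Hamiltonian
\begin{equation}\label{eq:H}
2H=|p_B|^2+L^2V,\qquad L:=|p_N|_{g_N}.
\end{equation}
The function $L$ is a first integral. Once $L$ is fixed, (\ref{eq:H})
defines the {\it reduced system} on $T^*B$, and the $N$-component of a
geodesic runs along a geodesic of $g_N$ with speed $LV$. Here $L$ and the
{\it drift} $LV$ play the roles of the Casimir and of the function $\nu$ in
\cite{BP}. The fibre over a critical point of $V$ is totally geodesic.

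Only part of our manifold will be a warped product, so we need an upper
bound for the entropy as an orbit average which makes sense everywhere.
The next lemma is the curvature estimate of A. Manning \cite{Man} with a
variable scale.

\begin{Lemma}\label{ent}
Let $(M,g)$ be a closed Riemannian $n$-manifold with curvature tensor
${\rm Rm}$. Let $\alpha$ be a positive Lipschitz function such that
$|{\rm Rm}|\leq k\alpha^2$, and $|\frac{d}{dt}\alpha(\gamma)|\leq
k\alpha(\gamma)^2$ almost everywhere along each unit-speed geodesic
$\gamma$. If every such $\gamma$ satisfies
\[\limsup_{t\to\infty}\frac1t\int_0^t\alpha(\gamma)\leq\bar\alpha,\]
then $\htop(g)\leq(2n-1)(2k+1)\,\bar\alpha$.
\end{Lemma}

\begin{proof} For a non-zero Jacobi field $J$ along $\gamma$ put
$E=\alpha^2|J|^2+|J'|^2$. Since $2\alpha|J||J'|\leq E$, we have almost
everywhere
\[\dot E\leq 2k\alpha^3|J|^2+2(1+k)\alpha^2|J||J'|\leq(3k+1)\,\alpha E.\]
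The norm $\sqrt E$ is equivalent to the Sasaki norm, so all Lyapunov
exponents are at most $(2k+1)\bar\alpha$. By Ruelle's inequality \cite{R},
the entropy of an invariant measure is at most the integral of the sum of
the positive exponents. The variational principle finishes the proof.
\end{proof}

We shall also use that, for a metric $dr^2+m_r$ on an interval times a
manifold,
\begin{equation}\label{eq:hess}
{\rm Hess}\,(r^2)=2\,dr^2+r\,\partial_rm_r .
\end{equation}

From now on $n\geq4$, $N=S^{n-2}$ and $g_N$ is a fixed smooth metric with
$\htop(g_N)>0$. For $S^2$ such a metric is given in \cite{KW}. On a sphere
of higher dimension, take any metric in which that $S^2$ is totally
geodesic.

The complement of an axis in $\R^n=\R^{n-1}\times\R$ is the product of an
open half-plane $\Pi$ with $N$. We use polar coordinates on $\Pi$, namely
the distance to the origin and the latitude $y\in(-\pi/2,\pi/2)$. We fix a
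metric $m$ on $S^{n-1}$ with
\[m=dy^2+g_N\quad\mbox{on the band }|y|\leq1 .\]
The letters $c$ and $C$, and the symbol $O(\cdot)$, refer to positive
constants which depend only on the fixed choices made in the constructions.
They never depend on the geodesic or on the parameters $s$, $T$ and $R$.

\section{Analysis of the Flow in the Core}\label{core}
In this section we construct metrics $G_s$ on $\R^n$ which agree with the
cone $dr^2+r^2m$ for $r\geq2$. We call the ball $\{r\leq2\}$ the {\it core}.

\subsection{The metrics}
Put $x=r-1$. Choose smooth positive functions $a$, $V_0$ and $\phi$ of
$r\in[0,\infty)$, and a smooth function $P$ of $r\in(1,\infty)$, such that:
\begin{itemize}
\item $a=1$ for $|x|\leq\frac14$, $a'>0$ for $|x|>\frac14$, and $a=r$ for
$r\geq2$;
\item $V_0=1-2x^3$ for $|x|\leq\frac14$, $V_0'<0$ for $x\neq0$, and
$V_0=r^{-2}$ for $r\geq2$;
\item $\phi'>0$, and $\phi=r$ for $r\geq2$;
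\item $P=\sqrt{x/2}$ for $0<x\leq\frac14$, and $P=0$ for $r\geq2$.
\end{itemize}
Define $V_2=-x$ for $x\leq\frac14$ and
\begin{equation}\label{eq:ric}
V_2=-\sqrt{1-V_0}\;P'-P^2/a^2\qquad\mbox{for }x>0 .
\end{equation}
The two definitions agree for $0<x\leq\frac14$, so $V_2$ is smooth. It
vanishes for $r\geq2$. Set $V=V_0+y^2V_2$, so that
\begin{equation}\label{eq:V}
V=1-2x^3-xy^2\qquad\mbox{for }|x|\leq\tfrac14 .
\end{equation}
Fix $y_1\in(0,\frac14)$ so small that on the set $|y|\leq2y_1$ we have
$V>0$ everywhere and $\partial_rV<0$ wherever $|x|\geq\frac14$. Let
$\chi(y)\in[0,1]$ be smooth, supported in $|y|<2y_1$, and equal to $1$
precisely when $|y|\leq y_1$. The formula
\[m_r^+=\chi\,(a^2dy^2+V^{-1}g_N)+(1-\chi)\,\phi^2m\]
defines a metric on $S^{n-1}$ for every $r\geq0$, and $m_r^+=r^2m$ for
$r\geq2$.

To close up at the origin, let $m^0$ be the round metric and choose
$\epsilon\in(0,\frac14)$ with $r^2m^0<m_r^+$ for $r\leq2\epsilon$. Let
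$\beta(r)$ be smooth and non-decreasing, equal to $0$ for $r\leq\epsilon$
and to $1$ for $r\geq2\epsilon$. Put
\[m_r=(1-\beta)\,r^2m^0+\beta\,m_r^+,\qquad G=dr^2+m_r .\]
Then $G$ is a smooth metric on $\R^n$. In the {\it tube}
$\{r\geq\frac12,\ |y|\leq y_1\}$ it is the warped product
$dr^2+a^2dy^2+V^{-1}g_N$. Consider the {\it box}
\[Q=\{|x|\leq\tfrac14,\ |y|\leq y_1\}\times N .\]
By construction, $\partial_rm_r$ is positive definite at all points with
$r>0$ outside $Q$, while
\begin{equation}\label{eq:deg}
\partial_rm_r=V^{-2}(6x^2+y^2)\,g_N\qquad\mbox{in }Q .
\end{equation}
The fibre over $x=y=0$ is totally geodesic and isometric to $(N,g_N)$.

Finally, let $\psi(r)$ be smooth, supported in $(\frac12,\frac32)$ and
equal to $x$ for $|x|\leq\frac13$. We set
\[G_s=(1+s\psi)\,G,\qquad 0\leq s\leq s_0,\]
where $s_0>0$ is small. In particular we require $s_0|\psi|\leq\frac12$.

\subsection{Time spent in the core}
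Let $r_s=\int_0^r\sqrt{1+s\psi}$ and $F_s=r_s^2$. The function $F_s$ is
smooth on $\R^n$ and is an increasing function of $r$.

\begin{Proposition}\label{convex}
If $s_0$ is small enough, $F_s$ is convex for $G_s$, and its Hessian is
positive definite when $s>0$. Moreover, a geodesic segment of $G_s$
contained in the core has length at most $C(1+T)$, where $T$ is the length
of its longest subsegment contained in $Q$.
\end{Proposition}

\begin{proof} We have $G_s=dr_s^2+(1+s\psi)m_r$ and
\[\partial_r\big((1+s\psi)m_r\big)=s\psi'm_r+(1+s\psi)\,\partial_rm_r .\]
For $|x|\leq\frac13$ both terms are non-negative, and the first is positive
definite if $s>0$. On the rest of the support of $\psi$ the form
$\partial_rm_r$ is uniformly positive definite, so the sum is positive
definite for small $s$. The first claim now follows from (\ref{eq:hess}).

Suppose that $F_s''\equiv0$ along a geodesic segment of length $1$. Then
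$s=0$, the function $r$ is constant along the segment, and the segment lies
in $Q$. By (\ref{eq:deg}), $L^2(6x^2+y^2)\equiv0$. If $L=0$ then $y$ moves
with unit speed, which is impossible because $2y_1<1$. Hence
$x\equiv y\equiv0$ and the segment lies in the interior of $Q$.

Call a segment of length $1$ in the core {\it bad} if it is not contained
in the interior of $Q$. The bad segments, with $s\in[0,s_0]$, form a
compact family. Therefore $\int F_s''\geq c$ along each of them. Since
$F_s'$ is non-decreasing and is bounded in the core, a geodesic segment in
the core contains at most $j$ non-overlapping bad segments, for some fixed
$j$. Cut the given segment into pieces of length $1$ and a remainder. The
pieces which are not bad form at most $j+1$ runs, each of length at most
$T$. So the total length is at most $j+(j+1)T+1$.
\end{proof}

\subsection{Leaving the box}
The next proposition says that a geodesic which stays long in $Q$ leaves
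the core almost radially.

\begin{Proposition}\label{exit}
If $s_0$ is small enough, there is $T_0\geq1$ with the following property.
Let $0<s\leq s_0$, and suppose that a unit-speed geodesic of $G_s$ stays in
$Q$ during a time interval of length $T\geq T_0$. Then it goes on, inside
the tube, to cross $r=2$, and at the crossing
\[\dot r\geq\tfrac12,\qquad L\leq2,\qquad y=O(T^{-1}),\qquad
p_y=O(T^{-3}).\]
\end{Proposition}

\begin{proof}
In the tube, $L$ is conserved and the unit cosphere bundle of $G_s$ is
\[p_r^2+p_y^2/a^2+L^2V-s\psi=1 .\]
In the time $t'$ given by $dt=(1+s\psi)\,dt'$, the reduced motion is the
Hamiltonian flow of one half of the left-hand side. If $L$ and $s$ are
small, the point $(x,y)$ moves in $Q$ with speed close to $1$ and
acceleration $O(L^2+s)$, so it leaves in bounded time. Thus, for $s_0$
small and $T_0$ large, $L\geq c$. Also $L\leq2$, since $V\geq\frac12$ in
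$Q$. Put
\[p=p_r/L,\quad q=p_y/L,\quad\sigma=s/L^2,\quad e=L^{-2}-1,\quad\tau=Lt'.\]
In the time $\tau$, which is comparable with $t$, the reduced motion has
Hamiltonian
\begin{equation}\label{eq:red}
\tfrac12\big(p^2+q^2/a^2+V-\sigma\psi\big)=\tfrac12(1+e).
\end{equation}
Dots denote $\tau$-derivatives in Steps 1--3. In $Q$ we have $\dot x=p$,
$\dot y=q$ and, by (\ref{eq:V}),
\begin{gather}
\ddot x=3x^2+\tfrac12y^2+\tfrac12\sigma,\qquad\ddot y=xy,\label{eq:hh}\\
p^2+q^2=e+2x^3+xy^2+\sigma x.\label{eq:en}
\end{gather}

\medskip
\noindent{\em Step 1, the middle of the stay:} Let the given interval be
$0\leq\tau\leq T'$, where $cT\leq T'\leq CT$, and let
$\zeta=\sin^4(\pi\tau/T')$. Then $\ddot\zeta^2\leq CT^{-4}\zeta$.
Integrating by parts twice,
\[\int\zeta\,\big(3x^2+\tfrac12y^2+\tfrac12\sigma\big)=\int\ddot\zeta\,x
\leq\int\zeta x^2+\frac14\int\frac{\ddot\zeta^2}{\zeta}
\leq\int\zeta x^2+CT^{-3}.\]
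So on the middle third $I$ of the interval,
\[\int_I(x^2+y^2+\sigma)=O(T^{-3}).\]
It follows that $\sigma=O(T^{-4})$ and, by (\ref{eq:hh}), that
$\int_I(|\ddot x|+|\ddot y|)=O(T^{-3})$. The first and the last third of
$I$ each contain a time at which $x$ and $y$ are $O(T^{-2})$. By the mean
value theorem each of $p$ and $q$ is $O(T^{-3})$ somewhere in $I$, and
hence throughout $I$. Thus there is a time at which
\begin{equation}\label{eq:mid}
x,\,y=O(T^{-2}),\qquad p,\,q=O(T^{-3}).
\end{equation}
Equation (\ref{eq:en}) then gives $e=O(T^{-6})$.

\medskip
\noindent{\em Step 2, the second integral:} The system (\ref{eq:hh}) is the
integrable case of the H\'enon-Heiles system which separates in parabolic
coordinates, cf. \cite{F}. Differentiation shows that
\[\K=2xq^2-2ypq+x^2y^2+\tfrac14y^4+\tfrac12\sigma y^2\]
is constant along its solutions, and $\K=O(T^{-8})$ by (\ref{eq:mid}).
Write $2x=\xi^2-\eta^2$ and $y=\xi\eta$ with $\xi\geq0$. Using
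(\ref{eq:en}) to eliminate $\eta^2(p^2+q^2)$, one finds
\[\K=(\xi q-\eta p)^2+\tfrac14\eta^8+\tfrac12\sigma\eta^4-e\eta^2 .\]
In particular $(T\eta)^8\leq C\big(1+(T\eta)^2\big)$. So for as long as the
geodesic remains in $Q$,
\begin{equation}\label{eq:eta}
\eta=O(T^{-1}),\qquad\xi q-\eta p=O(T^{-4}).
\end{equation}
Hence $y=O(T^{-1})$ and $x\geq-CT^{-2}$. Since $s>0$, the geodesic does
leave $Q$, by Proposition \ref{convex}. If $T_0$ is large, it can only do
so through the face $x=\frac14$.

At that moment $\xi^2=2x+O(T^{-2})$, and (\ref{eq:eta}) gives
$q=O(T^{-1})$. By (\ref{eq:en}), $p=\sqrt{2x^3}+O(T^{-2})$. Therefore
\begin{equation}\label{eq:slope}
q=\frac{yp}{\xi^2}+O(T^{-4})=\sqrt{x/2}\;y+O(T^{-3})=Py+O(T^{-3}).
\end{equation}

\medskip
\noindent{\em Step 3, from the box to the cone:} For $e=\sigma=0$ the system
(\ref{eq:red}) has the orbit $y=q=0$, $p=\sqrt{1-V_0}$, which goes from
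$r=\frac54$ to $r=2$ with $p>0$. Nearby orbits stay in the tube and define
a transition map $\Phi_{e,\sigma}(y,q)$ between these two sections. This
map is smooth in all its variables. It is odd in $(y,q)$, because $V$ is
even in $y$. So
\begin{align*}
\Phi_{e,\sigma}(y,q)={}&D\Phi_{0,0}(0)\,(y,q)+O\big(|(y,q)|^3\big)\\
&+O\big((|e|+\sigma)\,|(y,q)|\big).
\end{align*}
For our geodesic both error terms are $O(T^{-3})$. The linearized equations
are $\dot y=q/a^2$ and $\dot q=-V_2y$, and by (\ref{eq:ric}) they imply
\[\frac{d}{d\tau}(q-Py)=-\frac{P}{a^2}\,(q-Py).\]
Since $P(2)=0$, equation (\ref{eq:slope}) shows that $q=O(T^{-3})$ and
$y=O(T^{-1})$ at $r=2$. There $p_y=Lq$, and $dr/dt=Lp$ is close to
$\sqrt3/2$.
\end{proof}

\begin{Remark}{\rm If the potential had a non-degenerate minimum in the
$y$-direction, one would expect only an error of order $T^{-2}$ at the
exit. This is too large for Lemma \ref{neck} below. The degenerate term
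$xy^2$ allows a larger error, of order $T^{-1}$, but confines it to a
single direction. The function $P$ was chosen to turn that direction into
the harmless one, $p_y=0$.}
\end{Remark}

\section{Proof of Theorem A}\label{proof}

We begin with the part of the metric which does not depend on $R$. Identify
an open subset of $U$ with $\R^n$. Let $o$ be the origin, let $\rho$ be the
radial coordinate, and let $D=\{\rho\leq1\}$.

\begin{Lemma}\label{neck}
There are a smooth metric $g_\infty$ on $M\setminus\{o\}$ and $\delta_0>0$
such that $g_\infty=\bar g$ outside $U$, $g_\infty=d\rho^2+\rho^2m$ near
$D\setminus\{o\}$, and the following holds for $0<\delta\leq\delta_0$. A
unit-speed geodesic which leaves $D$ with
\[|y|\leq\delta_0,\qquad L\leq\delta_0,\qquad|p_y|\leq\delta\]
does not return to $D$ for a time at least $c\,\delta^{-1/3}$.
\end{Lemma}

\begin{proof}
Consider the cylinder $A=[-2,2]\times\R/2\pi\Z$ with the metric
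$dw^2+(1+w^6)\,d\theta^2$. Along its unit-speed geodesics the Clairaut
integral $\kappa=(1+w^6)\dot\theta$ is constant, and
\begin{equation}\label{eq:cl}
\dot w^2=\frac{w^6+1-\kappa^2}{1+w^6}.
\end{equation}
On $\{w<0\}$ let $Y$ be the unit vector field with $\kappa=1$ and
$\dot w>0$. Its orbits are geodesics asymptotic to the circle $w=0$. Its
dual 1-form $d\theta+|w|^3(1+w^6)^{-1/2}\,dw$ is closed. So near a point
$z$ with $w=-\frac32$ there are coordinates $(\varrho,y)$, with $z=(3,0)$,
in which $Y=\partial_\varrho$ and the metric is
$d\varrho^2+b(\varrho,y)^2dy^2$.

Embed $A$ in the part $\rho>2$ of the half-plane $\Pi$, and let
$A'=\{-\frac32\leq w\leq1\}$. Prolong the ray $\{y=0,\ 0<\rho\leq\frac32\}$
of $\Pi$ to a smooth embedded arc in such a way that the prolongation stays
in $\rho\geq\frac32$, meets $A'$ for the first time at $z$, and coincides
near $z$ with the orbit of $Y$. A thin strip $S$ around this arc has
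coordinates $(\varrho,y)$ which agree with $(\rho,y)$ for
$\varrho\leq\frac32$ and, after changing the sign of $y$ near $z$ if
necessary, with the coordinates above near $z$.

Extend $b$ to a positive function on $S$ with $b=\varrho$ for
$\varrho\leq\frac32$. If $S$ is thin enough, $d\varrho^2+b^2dy^2$ and the
metric of $A$ fit together to give a metric $g_B$ near $S\cup A'$. Let
$f>0$ be a function of $\varrho$ on $S$ with $f=\varrho$ for
$\varrho\leq\frac32$ and $f=1$ for $\varrho\geq2$, and put $f=1$ near $A'$.
The metric $g_B+f^2g_N$ near $(S\cup A')\times N$ agrees with the cone
$d\rho^2+\rho^2m$ near $D$. By a partition of unity, we extend these two
metrics to a metric $g_\infty$ on $M\setminus\{o\}$ which equals $\bar g$
outside $U$.

In $S$ the reduced Hamiltonian is
$\frac12\big(p_\varrho^2+p_y^2/b^2+L^2/f(\varrho)^2\big)$, so the set
$p_y=0$ is invariant. For small $y$ and $L$, an orbit which leaves $D$ with
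$p_y=0$ therefore runs along a line $y={\rm const}$ and then along an orbit
of $Y$ until it reaches $w=-1$. Orbits with small $p_y$ also reach $w=-1$,
with $w$ increasing, and without leaving $S\cup A'$. In $A'$ they trace
geodesics of $A$ with speed at most $1$. The Clairaut integral $\kappa$ of
such a geodesic, parametrized by arc length, is a smooth function of the
initial data $(y,p_y,L)$, and it equals $1$ when $p_y=0$. Hence
\[|\kappa^2-1|\leq C\delta=:\mu^6,\]
and $2\mu\leq1$ if $\delta_0$ is small. By (\ref{eq:cl}), $w$ keeps
increasing at least until $w=-\mu$, and $|\dot w|\leq\sqrt{65}\,\mu^3$ for
$-2\mu\leq w\leq-\mu$. Crossing this interval takes time at least
$\mu^{-2}/\sqrt{65}=c\,\delta^{-1/3}$.
\end{proof}

We now assemble the metrics and estimate their entropy. Let
$R\geq\max(4,2/\delta_0)$.

\begin{enumerate}

\item Identify $D$ with the ball $\{r\leq R\}$ of Section \ref{core} by
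$r=R\rho$. Define $g_s=R^{-2}G_s$ on $D$ and $g_s=g_\infty$ outside $D$.
Both formulas give the cone on $2/R\leq\rho\leq1$, so $g_s$ is a smooth
metric on $M$. We take
\[g=g_0,\qquad u=s_0\,\psi(R\rho),\]
with $u$ extended by zero. Then $(1+su)g=g_{ss_0}$, so it suffices to study
$g_s$ for $0\leq s\leq s_0$.

\item The metric $g_0$ has a totally geodesic submanifold isometric to
$(N,R^{-2}g_N)$. Hence
\[\htop(g_0)\geq R\,\htop(g_N).\]

\item From now on $0<s\leq s_0$. Define $\alpha=R/2$ for $\rho\leq2/R$,
$\alpha=1/\rho$ for $2/R\leq\rho\leq1$, and $\alpha=1$ outside $D$. The
curvature of $g_s$ is $O(R^2)$ in the core, $O(\rho^{-2})$ in the cone and
$O(1)$ outside $D$. Also $|\dot\alpha|\leq\alpha^2$ along unit-speed
geodesics. So Lemma \ref{ent} applies with $k$ independent of $R$ and $s$,
and it remains to bound the time averages of $\alpha$ by $C\log R$.

\item Fix a unit-speed geodesic of $g_s$. A {\it passage} is a maximal time
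interval during which it lies in $D$. By Proposition \ref{convex}, the
lengths of the passages are bounded by a number depending on $R$ and $s$,
and during a passage $\rho$ first decreases and then increases. Call a
passage {\it deep} if it meets $\rho<\frac12$. A deep passage has length at
least $1$. Outside the deep passages, $\alpha\leq2$.

\item Consider a deep passage, and let $T\geq0$ be the $G_s$-length of its
longest segment in $Q$. Its part in the cone consists of two segments on
which $\rho$ is monotone. In the cone $(\rho^2)''=2$. So on each of these
segments $\rho^2\geq4R^{-2}+t^2$, where $t\in[0,1]$ is the distance from the
end at which $\rho$ is smallest. Each contributes at most
\[\int_0^1\frac{dt}{\sqrt{4R^{-2}+t^2}}\leq\log(R+1)\]
to the integral of $\alpha$. By Proposition \ref{convex}, the part in the
core has $g_s$-length at most $C(1+T)/R$. Altogether
\begin{equation}\label{eq:pass}
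\int_{\rm passage}\alpha\leq C\,(\log R+T).
\end{equation}

\item Suppose that $T\geq T_0$. By Proposition \ref{exit}, the geodesic,
viewed as a unit-speed geodesic of $G_s$, crosses $r=2$ with
$\dot r\geq\frac12$, $L\leq2$, $y=O(T^{-1})$ and $p_y=O(T^{-3})$. In the
part $|y|\leq1$ of the cone, $L$ and $p_y$ are conserved, $\dot r$ is
non-decreasing and $\dot y=p_y/r^2$. So between $r=2$ and $r=R$ the
coordinate $y$ changes by at most
\[2|p_y|\int_2^\infty r^{-2}\,dr=|p_y| .\]
Passing from $G_s$ to $g_s$ divides the momenta of a unit covector by $R$.
Thus the geodesic leaves $D$ with $y=O(T^{-1})$, $L\leq2/R\leq\delta_0$ and
$|p_y|\leq CT^{-3}$. After increasing $T_0$, independently of $R$ and $s$,
we may apply Lemma \ref{neck} with $\delta=CT^{-3}$. We conclude that the
passage is followed by an excursion outside $D$ which lasts a time at least
$cT$.

\item Let $\ell\geq1$ be the length of a deep passage and
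$\ell'\in(0,\infty]$ the length of the excursion outside $D$ which follows
it. By the previous step, $T\leq T_0+C\ell'$ in all cases. So
(\ref{eq:pass}) gives
\[\int_{\rm passage}\alpha\leq C\,(\ell+\ell')\log R .\]
Different passages are followed by different excursions. Adding these
inequalities and using step (4), we obtain
\[\int_0^t\alpha\leq C\,t\log R+C_{R,s},\]
where the last term accounts for the first and the last passage which meet
$[0,t]$. Lemma \ref{ent} now yields $\htop(g_s)\leq C\log R$, and Theorem A
is proved.

\end{enumerate}

\begin{proof}[Proof of Corollary B]
Take $g$ and $u$ from Theorem A, with $R$ so large that
$C\log R<\varepsilon cR$. Multiply $g$ by a constant so that $\htop(g)=1$;
this does not affect ratios of entropies. Let $\sigma:\R\to[0,1]$ be a
smooth function whose zero set is $F$, and put
$g_\lambda=(1+\sigma(\lambda)u)\,g$.
\end{proof}

\subsection{A variation}\label{var}
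Since our perturbation is conformal, it can be produced by changing the
energy of a fixed mechanical system. With $g$ and $u$ as in Theorem A, put
\[g'=(1+u)\,g,\qquad W=-\frac{1}{2(1+u)},\qquad
H=\tfrac12|p|_{g'}^2+W .\]
For $E\in[0,\frac12]$ we have $E>\max W$, and the Jacobi metric of the
level $H=E$ is
\[2(E-W)\,g'=(1+2E)(1+su)\,g,\qquad s=\frac{2E}{1+2E}.\]
The Hamiltonian flow on this level is the geodesic flow of the Jacobi
metric, run with speed $2(E-W)\in[\frac23,3]$. By Abramov's formula and the
variational principle, such a time change multiplies the topological
entropy by a number in the same interval. Hence the entropy is at least
$cR$ for $E=0$ and at most $C\log R$ for $0<E\leq\frac12$. For large $R$ it
is therefore a discontinuous function of the energy at $E=0$.

\subsection{Dimension three}\label{three}
The construction needs a fibre of dimension at least two, to carry the
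entropy, and a base of dimension two, to hold both the equilibrium and the
closed geodesic which detains the outgoing orbits. This is why $n\geq4$.
Together with the results for surfaces recalled in the Introduction,
Theorem A leaves one dimension undecided.

\medskip

\noindent{\bf Question.} Is $\htop$ continuous on $\mathcal R(M)$ when $M$
is a closed 3-manifold?

\medskip

We also point out that we do not claim that the perturbed metrics have zero
entropy. We do not know whether a sequence of metrics with zero topological
entropy can converge in the $C^\infty$ topology to a metric with positive
entropy.

\end{document}
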